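\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\def\N{\mathbb{N}}\def\R{\mathbb{R}}\def\T{\mathbb{T}}\def\E{\mathbb{E}}
\def\cZ{\mathcal{Z}}\def\cX{\mathcal{X}}\def\cS{\mathcal{S}}\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}\def\cN{\mathcal{N}}\def\cK{\mathcal{K}}\def\cR{\mathcal{R}}
\def\cP{\mathcal{P}}\def\cL{\mathcal{L}}\def\cF{\mathcal{F}}\def\cO{\mathcal{O}}
\def\Tr{\mathrm{Tr}}\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{Classical limit of the $\Phi^4_3$ quantum dynamics\\
by transport of Wigner measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
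We study the real-time dynamics of the renormalized $\Phi^4$ quantum field in
two space dimensions as Planck's constant tends to zero. For every family of
states with bounded energy above the vacuum, we prove that the Wigner measures
live on the classical energy space and are transported, for all times, by the
flow of the cubic Klein--Gordon equation. The result is uniform in the
ultraviolet and volume cutoffs, so it persists when they are removed before the
classical limit is taken. Every classical state of finite energy is reached.
This carries the propagation theorems of \cite{AN2,LP,AF} over to a relativistic
field with infinite mass renormalization.
\end{abstract}

\section{Introduction}

This paper is concerned with the classical limit of a self-interacting Bose
field. In second quantization, this limit and the mean field limit are one
problem: the commutation relations carry a small parameter $\eps$, and a
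nonlinear field equation should replace the quantum evolution as $\eps\to0$.
Relativistic fields add a difficulty. Their Hamiltonians contain divergent
counterterms which are absent from the classical equation, and these must cancel
against vacuum fluctuations in each state and at each time.

Two methods have been developed. The coherent state method of Hepp \cite{Hep}
covers the $P(\phi)_2$ models, in one space dimension; see \cite{Don,AZ} and the
recent refinements \cite{AMZ,Mal}. The Wigner measures of Ammari and Nier
\cite{AN1,AN2} allow general states. Liard and Pawilowski \cite{LP} proved that,
for interactions with compact kernels, a bound on one moment of the number
operator is enough for these measures to follow the Hartree flow. Ammari and
Falconi \cite{AF} treated the renormalized Nelson model, whose divergence is
removed by an explicit unitary transformation of Fock space.

The $\Phi^4_3$ model is the basic example which lies outside this setting. It
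needs an infinite mass renormalization, and removing the cutoff forces one to
leave Fock space \cite{Gl,GJ}. The model has been constructed in several ways
\cite{GJ,FO,MS,BFS,GH}, and large deviation principles describe the
semiclassical behaviour of its Euclidean and stochastic versions \cite{HW,KM}.
To our knowledge the classical limit of its real-time dynamics was open, even
for special initial states. We prove it here for all states of bounded energy
and all times. The hypothesis is that of \cite{LP}, with the renormalized
Hamiltonian in place of the number operator.

Our main tool is the representation of the energy of a positive wave function as
the cost of a stationary stochastic control, which goes back to Holland
\cite{Hol}. We renormalize this cost by two shifts of the control. This idea is
due to Barashkov and Gubinelli \cite{BG1}, who also used Euler--Lagrange
equations for the control in infinite volume \cite{BG2}. They filter the noise
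by scales, whereas we filter it by imaginary time, which gives access to excited
states of the Hamiltonian. The passage from a Liouville equation to the flow,
and the final truncation, follow \cite{AN2,LP,AL}.

\bigskip
\noindent
Let $0<a\le1$ and $L\ge1$ with $L/a\in\N$. On the lattice
$\T=(a\mathbb Z/L\mathbb Z)^2$ we write $\int u=a^2\sum_xu(x)$, and on its dual
group $\int dk=L^{-2}\sum_k$. Let $\cZ=\R^{\T}$, with scalar product
$\la u,v\ra=\int uv$, norm $\|\cdot\|$ and gradient $\nabla$. We denote by
$\partial^a$ the forward difference gradient on $\T$, by $\Delta^a$ the lattice
Laplacian, and we set
\[
\omega=(1-\Delta^a)^{1/2},\qquad
\omega(k)^2=1+4a^{-2}\sum_{i=1,2}\sin^2(ak_i/2).
\]
We abbreviate $\omega_1=\omega(k_1)$, $\omega_{12}=\omega(k_1+k_2)$, and so on.
The Hilbert space is $L^2(\cZ)$, the Schr\"odinger representation of the bosonic
Fock space. The fields $\phi(f)=\la\phi,f\ra$ and $\Pi(g)=-i\eps\la g,\nabla\ra$
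satisfy $[\phi(f),\Pi(g)]=i\eps\la f,g\ra$. The Hamiltonian is
\begin{equation}\label{H}
\begin{split}
H_\eps&=-\frac{\eps^2}2\nabla^2+\frac12\|\omega\phi\|^2-\frac\eps2\Tr\,\omega+V(\phi),\\
V(\phi)&=\int\Big(\frac14\wick{\phi^4}+\frac92\beta\phi^2\Big)-E_{\rm vac}.
\end{split}
\end{equation}
Here $\wick{\phi^4}=\phi^4-6c\phi^2+3c^2$,
\begin{equation}\label{ct}
c=\frac\eps2\int\frac{dk}{\omega(k)},\qquad
\beta=\frac{\eps^2}2\iint
\frac{dk_1\,dk_2}{\omega_1\omega_2(\omega_1+\omega_2+\omega_{12})^2},
\end{equation}
and $E_{\rm vac}$ is chosen so that $\inf\sigma(H_\eps)=0$. These are the usual
counterterms of the model. Indeed, symmetrizing in the three frequencies gives
$9\beta=6\eps^2\int_\R dt\int\mathcal C_t^3$, where $\mathcal C_t$ is the kernel
of $e^{-|t|\omega}/(2\omega)$. As $a\to0$, $c$ diverges like $\eps/a$ and
$\beta$ like $\eps^2\log(1/a)$. The mass $m>0$ and the coupling $\lambda>0$ have
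been scaled to one, so $\eps$ stands for $\lambda\hbar/m$.

The classical phase space is the real space $\cX=H^1(\R^2)\times L^2(\R^2)$. The
energy of $z=(\phi,\Pi)$ is
\[
\cE(z)=\int_{\R^2}\frac12\big(\Pi^2+|\partial\phi|^2+\phi^2\big)+\frac14\phi^4,
\]
and $\Phi_t$ denotes the flow on $\cX$ of the Klein--Gordon equation
\begin{equation}\label{KG}
\dot z=\mathbf v(z),\qquad \mathbf v(\phi,\Pi)=(\Pi,\ \Delta\phi-\phi-\phi^3).
\end{equation}

Let $\cS$ be the real Schwartz space of $\R^2$. We regard $f\in\cS$ as an
element of $\cZ$ by restricting it to $a\mathbb Z^2$ and summing over the
periods. For $\xi=(f,g)\in\cS^2$ put
\[
W(\xi)=e^{i(\phi(f)+\Pi(g))},\qquad \xi(z)=\int_{\R^2}(\phi f+\Pi g),\qquad
\hat\mu(\xi)=\int_{\cX}e^{i\xi(z)}d\mu(z).
\]

\begin{dfn}
A family $(\varrho_\eps)$ of normal states \emph{converges} to a Borel
probability measure $\mu$ on $\cX$ if $\Tr[\varrho_\eps W(\xi)]\to\hat\mu(\xi)$
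for all $\xi\in\cS^2$ as $\eps\to0$. Its \emph{Wigner measures} are its limits
along sequences $\eps_j\to0$.
\end{dfn}

We make two assumptions.
\begin{itemize}
\item[\bf(A1)] The cutoffs depend on $\eps$, with $a\to0$ and $L\to\infty$ as
$\eps\to0$. No relation between $\eps$, $a$ and $L$ is imposed.
\item[\bf(A2)] There is $\delta>0$ such that
$\sup_\eps\Tr[\varrho_\eps H_\eps^{\delta}]<\infty$.
\end{itemize}
In particular (A1) allows both counterterms to tend to infinity arbitrarily
fast.

\begin{thm}\label{main}
Assume {\rm(A1)--(A2)} and let
$\varrho_\eps(t)=e^{-itH_\eps/\eps}\varrho_\eps e^{itH_\eps/\eps}$. Every
sequence $\eps_j\to0$ has a subsequence along which $\varrho_\eps$ converges to
a probability measure on $\cX$. If $\varrho_\eps$ converges to $\mu$ along a
sequence, then along the same sequence $\varrho_\eps(t)$ converges to
$(\Phi_t)_*\mu$, for every $t\in\R$.
\end{thm}

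The next statement shows that (A2) leaves room for all classical data.

\begin{thm}\label{reach}
Assume {\rm(A1)}. For every Borel probability measure $\mu$ on $\cX$ with
$\int\cE\,d\mu<\infty$, there are normal states $\varrho_\eps$ which converge to
$\mu$ and satisfy $\Tr[\varrho_\eps H_\eps]\to\int\cE\,d\mu$.
\end{thm}

We neither use nor prove uniqueness of the continuum limit at fixed $\eps$.
Theorem~\ref{main} passes to each of its limit points, as follows.

\begin{cor}\label{cont}
Let $(a_j,L_j)\to(0,\infty)$. Let $\varrho_{\eps,j}$ be normal states for these
cutoffs which satisfy {\rm(A2)} uniformly in $j$, and let
\[
\mathcal G_\eps(t,\xi)=\lim_j\Tr[\varrho_{\eps,j}(t)W(\xi)],
\]
the limit being taken along a free ultrafilter if necessary. If
$\mathcal G_\eps(0,\cdot)\to\hat\mu$ pointwise as $\eps\to0$, for a probability
measure $\mu$ on $\cX$, then
$\mathcal G_\eps(t,\xi)\to\int e^{i\xi(\Phi_tz)}d\mu(z)$ for all $t$ and $\xi$.
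\end{cor}

\begin{proof}
Fix $(t,\xi)$ and a dense sequence $(\xi_n)$ in $\cS^2$. Choose
$j(\eps)\ge1/\eps$ such that the trace is within $\eps$ of $\mathcal G_\eps$ at
$(t,\xi)$ and at the points $(0,\xi_n)$, $n\le1/\eps$. Then $\mu$ is the only
Wigner measure of $(\varrho_{\eps,j(\eps)})$, and Theorem~\ref{main} applies.
\end{proof}

The proof of Theorem~\ref{main} runs as follows.
\begin{enumerate}
\item To a positive wave function we attach a stationary diffusion $X+Z$, with
$X$ the free field. Completing a square cancels $\beta$ in the energy
(Lemma~\ref{square}).
\item A state of bounded energy is an almost optimal control. Comparing it with
a local modification gives bounds that do not depend on the volume
(Propositions~\ref{coercive} and~\ref{apriori}).
\item The central step identifies the force $\wick{\phi^3}+9\beta\phi$ with the
cube of a smeared field, as an operator on states of bounded energy
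(Proposition~\ref{force}). We differentiate the cost along a translation
corrected by a small random term. Positivity of $e^{-tH_\eps}$ then extends the
estimate to complex wave functions.
\item It follows that Weyl operators almost preserve the energy, and that the
Wigner measures solve the Liouville equation of \eqref{KG}.
\item The superposition principle and a truncation in energy finish the proof.
\end{enumerate}

\section{Quantum and classical dynamics}

\subsection{The Hamiltonian with cutoffs}

We drop the index $\eps$ and put $G=1+H$ and $P_R=1_{[0,R]}(G)$. For fixed
parameters, $H$ is a Schr\"odinger operator in finite dimension, and its
potential is a polynomial which grows like $\|\phi\|^4$. The following facts are
therefore standard; the constants implicit in them never enter our estimates.
The operator is essentially self-adjoint on $C_c^\infty(\cZ)$, has discrete
spectrum, and has a normalized ground state $\Omega>0$. For $t>0$, $e^{-tH}$
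preserves positivity and maps $L^2$ into the Schwartz space. Harnack's
inequality and the interior gradient estimate, on balls of radius
$(1+\|\phi\|)^{-2}$, show that $\nabla\log\Omega$ has polynomial growth.

For Schwartz functions $\Psi$, integration by parts gives
\begin{equation}\label{forms}
\la\Psi,H\Psi\ra=\tfrac12\|(\eps\nabla+\omega\phi)\Psi\|^2+\la\Psi,V\Psi\ra
=\tfrac{\eps^2}2\|\Omega\nabla(\Psi/\Omega)\|^2 .
\end{equation}
Let $\cL_0=\frac\eps2\nabla^2-\la\omega\phi,\nabla\ra$. If $\Psi>0$ is smooth
and $u_\Psi=\eps\log\Psi+\frac12\la\phi,\omega\phi\ra$, then
\begin{equation}\label{HJ}
H\Psi/\Psi=V-\cL_0u_\Psi-\tfrac12\|\nabla u_\Psi\|^2 .
\end{equation}
For $A=\phi(f)+\Pi(g)$ the Heisenberg equation reads
\begin{equation}\label{Heis}
\dot A:=\frac i\eps[H,A]=\Pi(f)-\phi(\omega^2g)-\cF(g),\qquad
\cF(g)=\la\nabla V(\phi),g\ra .
\end{equation}
Finally, $\cP$ denotes the set of functions $\Psi_0+\tau e^{-\|\phi\|^2}$ with
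$0\le\Psi_0\in C_c^\infty(\cZ)$ and $\tau>0$. It is dense among the non-negative
Schwartz functions, and among the non-negative elements of the form domain, in
the respective topologies.

\subsection{The nonlinear (Klein--Gordon) equation}

\begin{prop}\label{flow}
Equation \eqref{KG} defines a continuous global flow $\Phi_t$ on $\cX$, which
conserves $\cE$. Suppose that $z\in C([0,T];L^2\times H^{-1})$ satisfies
$z(0)\in\cX$, $\int_0^T\cE(z(t))dt<\infty$ and
$z(t)=z(0)+\int_0^t\mathbf v(z(s))ds$. Then $z(t)=\Phi_tz(0)$.
\end{prop}

\begin{proof}
The first assertion is classical, since $\phi\mapsto\phi^3$ is Lipschitz from
bounded subsets of $H^1$ to $L^2$ and the energy is coercive. For the second,
the linear flow is unitary on $L^2\times H^{-1}$, and
\[
\|\phi^3-\psi^3\|_{H^{-1}}\le C\|\phi^3-\psi^3\|_{L^{3/2}}
\le C\big(\|\phi\|_{H^1}^2+\|\psi\|_{H^1}^2\big)\|\phi-\psi\|_{L^2}.
\]
The bracket is integrable in time along the two solutions. Duhamel's formula and
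Gronwall's lemma conclude.
\end{proof}

\section{Estimates uniform in the cutoffs}

Throughout this section $\eps\le1$. Constants do not depend on $\eps$, $a$, $L$
or the state, nor on the parameters $\ell,\eta,\Lambda$ introduced below, unless
an index says so.

\subsection{The diffusion attached to a positive wave function}

Fix $\Psi\in\cP$ with $\|\Psi\|=1$ and let $b=\nabla u_\Psi$. The equation
\[
d\phi=\big(b(\phi)-\omega\phi\big)dt+\sqrt\eps\,dB,
\]
with $B$ a standard Brownian motion in $\cZ$, has the Lipschitz drift
$\eps\nabla\log\Psi$ and the invariant law $\Psi^2d\phi$. We consider its
stationary solution $(\phi(t))_{t\in\R}$ on the canonical path space, with the
natural filtration. A process is called \emph{stationary} if it is obtained from
one random variable by the time shifts. It is \emph{admissible} if it is
moreover $\cZ$-valued, adapted and locally absolutely continuous, and if it and
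its time derivative have finite moments of all orders. Expectations $\E$ of
stationary processes are taken at any fixed time. Put
\[
D=\partial_t+\omega,\qquad D^{-1}U(t)=\int_0^\infty e^{-s\omega}U(t-s)\,ds .
\]
The process $X(t)=\sqrt\eps\int_{-\infty}^te^{-(t-s)\omega}dB(s)$ is Gaussian,
with generator $\cL_0$ and covariance $\eps e^{-|t-s|\omega}/(2\omega)$. The
difference $Z=\phi-X$ is admissible and $DZ=b(\phi)$. For admissible $Z'$ define
the cost
\[
\cJ(Z')=\E\big[\tfrac12\|DZ'\|^2+V(X+Z')\big].
\]
We write $\cJ'[h]=\E[\la b,Dh\ra+\la\nabla V(\phi),h\ra]$ for the derivative of
$\cJ$ at $Z$ in an admissible direction $h$.

\begin{lm}\label{control}
{\rm(i)} $\cJ(Z)=\la\Psi,H\Psi\ra$, and $\cJ(Z')\ge0$ for every admissible
$Z'$.\\
{\rm(ii)} If $h$ is admissible and $\|h\|\le M$ almost surely, then
$|\cJ'[h]|\le3M\eps^{-1}\|G^{3/2}\Psi\|^2$.
\end{lm}

\begin{proof}
(i) The equality is \eqref{forms}. Next apply It\^o's formula to $u=u_\Omega$
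along the stationary process $X+Z'$. By \eqref{HJ} and $H\Omega=0$,
\[
0=\E\big[\cL_0u+\la DZ',\nabla u\ra\big]
=\E\big[V-\tfrac12\|\nabla u\|^2+\la DZ',\nabla u\ra\big]\le\cJ(Z').
\]
(ii) Let $\Psi'=H\Psi$. The gradient of \eqref{HJ} is
\[
(\cL_0+\la b,\nabla\ra)b=\omega b+\nabla V-\nabla(\Psi'/\Psi).
\]
Since $\la b(\phi),h\ra$ is stationary, It\^o's formula gives
$\cJ'[h]=\E\la\nabla(\Psi'/\Psi),h\ra$. Now
\[
\Psi^2\nabla(\Psi'/\Psi)=\Psi\,\Omega\nabla(\Psi'/\Omega)-\Psi'\,\Omega\nabla(\Psi/\Omega).
\]
By \eqref{forms} and the Cauchy--Schwarz inequality, the $L^1$ norm of the right
side is at most $2\sqrt2\,\eps^{-1}\|G^{3/2}\Psi\|^2$.
\end{proof}

\subsection{Renormalization of the cost}

Write $X(x)=\int\hat X(k)e^{ikx}dk$ and
\[
I_n[\kappa](x)=\int\kappa(k_1,\dots,k_n)\,\wick{\hat X(k_1)\cdots\hat X(k_n)}\,
e^{i(k_1+\dots+k_n)x}\,dk_1\cdots dk_n .
\]
We introduce the stationary fields
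\begin{gather*}
X_2=I_2\Big[\frac1{\omega_1+\omega_2+\omega_{12}}\Big],\qquad
X_3=I_3\Big[\frac1{\omega_1+\omega_2+\omega_3+\omega_{123}}\Big],\\
Y=D^{-1}X_3,\qquad X_4=X_2^2-\beta,\qquad X_5=X_2X_3-3\beta X .
\end{gather*}
Note that $\E X_2(x)^2=\beta$, and that $(\omega-\cL_0)X_n=\wick{X^n}$ for
$n=2,3$. Let
\[
\Gamma(u,v)=u\,\omega v+v\,\omega u-\omega(uv).
\]
To the process $Z$ we associate
\begin{equation}\label{vw}
v=Z+Y,\qquad w=DZ+X_3+3X_2Z=Dv+3X_2(v-Y).
\end{equation}

\begin{lm}\label{square}
For every admissible $\zeta$,
\begin{multline*}
\cJ(Z+\zeta)-\cJ(Z)=\E\Big[\tfrac12\|w+(D+3X_2)\zeta\|^2-\tfrac12\|w\|^2\\
+\tfrac14\int\big((v+\zeta)^4-v^4\big)+\int_0^1\cR(v+\tau\zeta;\zeta)\,d\tau\Big],
\end{multline*}
where
\begin{gather*}
\cR(v;\zeta)=\int\zeta\,(\Xi_0+\Xi_1v+\Xi_2v^2)-3\int X_2\,\Gamma(v-Y,\zeta),\\
\Xi_0=-3X_5+9X_4Y+3XY^2-Y^3,\\
\Xi_1=-9X_4-6XY+3Y^2,\qquad \Xi_2=3(X-Y).
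\end{gather*}
\end{lm}

\begin{proof}
Let $U$ be admissible and $n\in\{2,3\}$. Stationarity of $\la X_n,U\ra$ gives
$\E[\la\cL_0X_n,U\ra+\la X_n,\dot U\ra]=0$, that is,
\begin{equation}\label{ibp}
\E\la\wick{X^n},U\ra=\E\la X_n,DU\ra .
\end{equation}
Let $Z'$ be admissible. Up to a constant independent of $Z'$,
\[
\E V(X+Z')=\E\int\Big(\wick{X^3}Z'+\tfrac32\wick{X^2}Z'^2+XZ'^3+\tfrac14Z'^4
+9\beta XZ'+\tfrac92\beta Z'^2\Big).
\]
Apply \eqref{ibp} to the first two terms, with
$D(Z'^2)=2Z'DZ'-\Gamma(Z',Z')$. Completing the square in $DZ'$, we obtain
\[
\cJ(Z')=\text{const}+\E\big[\tfrac12\|DZ'+X_3+3X_2Z'\|^2+\mathcal U(Z')\big],
\]
where
\[
\mathcal U(Z')=\int\Big(-3X_5Z'-\tfrac92X_4Z'^2-\tfrac32X_2\Gamma(Z',Z')
+XZ'^3+\tfrac14Z'^4\Big).
\]
For any $v$, the derivative of $\mathcal U$ at $v-Y$ in the direction $\zeta$ is
$\int v^3\zeta+\cR(v;\zeta)$. The claim follows by integrating along the segment
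from $Z$ to $Z+\zeta$.
\end{proof}

We measure random fields on $\T$ in norms which average over space and
probability together. For $\ell\ge1$ let
\[
\chi(x)=\Big(1+\frac{L^2}{\pi^2\ell^2}\sum_{i=1,2}\sin^2\frac{\pi x_i}L\Big)^{-2},
\qquad|\chi|=\int\chi,\qquad \mathbf E[u]=\frac1{|\chi|}\,\E\int\chi u .
\]
Then $0<\chi\le1$ and $C^{-1}\le|\chi|\le C\ell^2$. Let $\|u\|_p$ be the $L^p$
norm for the probability $\mathbf E$, and let $\|u\|_*=\|u/\chi\|_\infty$. Fix a
dyadic partition of unity $S_K=\vartheta(\omega/K)$, $K=1,2,4,\dots$, with
$\vartheta\in C_c^\infty(\frac12,2)$. Fix also
$\tilde S_K=\tilde\vartheta(\omega/K)$, where
$\tilde\vartheta\in C_c^\infty(\frac14,4)$ equals $1$ on the support of
$\vartheta$. Put
\[
\|u\|_{s,p}=\sup_KK^s\|S_Ku\|_p,\qquad s\in\R,\quad p\in[1,\infty]\cup\{*\}.
\]
The rules of calculus for these norms are collected in Lemma~\ref{besov}. By
Lemma~\ref{gauss} and Lemma~\ref{besov}(b), for every $p<\infty$,
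\begin{equation}\label{noise}
\|X\|_{-\frac12,p}+\|X_2\|_{0,p}+\|X_3\|_{-\frac12,p}+\|Y\|_{\frac12,p}
+\sum_{j=0}^2\|\Xi_j\|_{-\frac35,p}\le C_p\sqrt\eps .
\end{equation}
Set $\cN(u)=\|u\|_{3/4,2}^2+\|u\|_4^4$ and $q=36/17$. H\"older's inequality on
each dyadic block gives
\begin{equation}\label{interp}
\|u\|_{\frac23,q}\le C\|u\|_{\frac34,2}^{8/9}\,\|u\|_4^{1/9}\le C\,\cN(u)^{1/q}.
\end{equation}

\begin{lm}\label{rem}
For all random fields $u$ and $\psi$,
\begin{align}
\|X_2(u-Y)\|_{-\frac14,2}^2&\le C\eps\,(1+\cN(u)),\label{X2Z}\\
|\E\,\cR(u;\chi\psi)|&\le C\sqrt\eps\,|\chi|\,\big(1+\cN(u)+\cN(\psi)\big).\label{Rest}
\end{align}
\end{lm}

\begin{proof}
Since $\frac12=\frac1{36}+\frac1q$, Lemma~\ref{besov}(b) bounds the norm in
\eqref{X2Z} by $C\|X_2\|_{-1/4,36}\|u-Y\|_{1/2,q}$. Then use \eqref{noise} and
\eqref{interp}.

For $j\le2$ we have
$|\mathbf E[\Xi_ju^j\psi]|\le C\|\Xi_j\|_{-3/5,36}\|u^j\psi\|_{2/3,36/35}$. In
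the Leibniz rule for the last norm, one factor is measured in
$\|\cdot\|_{2/3,q}$ and at most two in $\|\cdot\|_4$. As
$\frac1q+\frac12=\frac{35}{36}$, that norm is at most $C(1+\cN(u)+\cN(\psi))$.
Finally, Lemma~\ref{besov}(b),(d) gives
\[
|\mathbf E[X_2\,\chi^{-1}\Gamma(u-Y,\chi\psi)]|
\le C\|X_2\|_{-\frac1{20},18}\,\|u-Y\|_{\frac12,q}\,\|\psi\|_{\frac23,q},
\]
and \eqref{Rest} follows.
\end{proof}

We also need to invert $D+3X_2$, up to an error that is a function. As in
\cite{BG1,GH}, we split the noise at a random threshold.

\begin{lm}\label{split}
There is $\eta_0\in(0,1]$ such that for $0<\eta\le\eta_0$ one can write
$X_2=X_2^\sharp+X_2^\flat$, with stationary adapted fields, so that:
\begin{itemize}
\item[\rm(i)] $\|X_2^\sharp\|_{-1/4,\infty}\le C\eta$ and
$\|X_2^\flat\|_4\le C\sqrt\eps\,\eta^{-1/8}$;
\item[\rm(ii)] for every stationary adapted $U$ with finite moments of all
orders, the equation $(D+3X_2^\sharp)h=U$ has an admissible solution, and
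$\|h\|_{3/4,p}\le C\|U\|_{-1/4,p}$ for all $p\in[1,\infty]\cup\{*\}$.
\end{itemize}
\end{lm}

\begin{proof}
Let $X_2^\sharp=\sum_K\tilde S_K\big(S_KX_2\cdot1_{|S_KX_2|\le\eta K^{1/4}}\big)$.
The first bound in (i) holds because $S_J\tilde S_K=0$ unless $J$ and $K$ are
comparable. For the second, \eqref{noise} gives
\[
\|X_2^\flat\|_4\le C\sum_K(\eta K^{1/4})^{-1/8}\,\big\||S_KX_2|^{9/8}\big\|_4
\le C\sqrt\eps\,\eta^{-1/8}.
\]
By Lemma~\ref{besov}(b),(c), the map $h\mapsto3D^{-1}(X_2^\sharp h)$ has norm at
most $C\eta$ for $\|\cdot\|_{3/4,p}$, uniformly in $p$. So the Neumann series
solves the equation if $\eta_0$ is small. Its terms are stationary and adapted,
and the equation provides the moments of $\dot h$.
\end{proof}

\subsection{Energy estimates}

\begin{prop}\label{coercive}
There are $\eps_0>0$ and $\ell_0\ge1$ such that, for $\eps\le\eps_0$ and
$\ell\ge\ell_0$, the fields \eqref{vw} satisfy
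\[
\|w\|_2^2+\cN(v)\le C\Big(\frac{\la\Psi,H\Psi\ra}{|\chi|}+\sqrt\eps\Big).
\]
\end{prop}

\begin{proof}
Let $\cK=\frac12\|w\|_2^2+\frac14\|v\|_4^4$. We have $v=D^{-1}(w-3X_2(v-Y))$.
Lemma~\ref{besov}(c) and \eqref{X2Z} give $\cN(v)\le C\cK+C\eps(1+\cN(v))$.
Since $\cN(v)$ is finite, for small $\eps$
\begin{equation}\label{NK}
\cN(v)\le C(\cK+\eps).
\end{equation}

We now build a competitor. Take $\eta=\eta_0$ in Lemma~\ref{split} and solve
$(D+3X_2^\sharp)v_0=3X_2Y$. Then $\|v_0\|_{3/4,4}\le C\eps$, and
\[
w_0:=Dv_0+3X_2(v_0-Y)=3X_2^\flat v_0
\]
satisfies $\|w_0\|_2\le C\eps$. Put $\zeta=\chi(v_0-v)$ and
$e=\chi^{-1}[\omega,\chi](v_0-v)$. Then
\[
v+\zeta=(1-\chi)v+\chi v_0,\qquad
w+(D+3X_2)\zeta=(1-\chi)w+\chi(w_0+e),
\]
and $\|e\|_2^2\le C\ell^{-2}(\cN(v)+\eps)$ by Lemma~\ref{besov}(d). Insert this
in Lemma~\ref{square}, and use \eqref{Rest} and the convexity of the square and
the fourth power:
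\[
\frac{\cJ(Z+\zeta)-\cJ(Z)}{|\chi|}
\le-\cK+C\ell^{-2}\cN(v)+C\sqrt\eps\,(1+\cN(v)).
\]
By Lemma~\ref{control}(i), the left side is at least
$-\la\Psi,H\Psi\ra/|\chi|$. For large $\ell$ and small $\eps$, \eqref{NK} allows
us to absorb the terms containing $\cN(v)$.
\end{proof}

From now on we assume (A1). Fix $0\le\theta\in C_c^\infty(\R^2)$ with integral
one. For $\Lambda\ge1$ let $\theta_\Lambda=\Lambda^2\theta(\Lambda\,\cdot)$ and
$u_\Lambda=\theta_\Lambda*u$. Thus
$\phi_\Lambda(x)=\phi(\theta_\Lambda(x-\cdot))$, and likewise for $\Pi$.

\begin{prop}\label{apriori}
The following hold as inequalities between quadratic forms.
\begin{itemize}
\item[\rm(i)] There is a continuous seminorm $|\cdot|_{\cS}$ on $\cS$ such that
$\phi(f)^2+\Pi(f)^2\le|f|_{\cS}^2\,G$ for all $f\in\cS$ and $\eps\le\eps_0$.
\item[\rm(ii)] If $\ell\ge\ell_0$ and $\eps$ is small enough, depending on
$\Lambda$, then
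\[
\int\chi\,\big(\Pi_\Lambda^2+|\partial^a\phi_\Lambda|^2+\phi_\Lambda^2+\phi_\Lambda^4\big)
\le CH+C_\Lambda\ell^2\sqrt\eps .
\]
\end{itemize}
\end{prop}

\begin{proof}
First let $\Psi\in\cP$ be normalized. The expectation in $\Psi$ of a function of
$\phi$ is its expectation along the diffusion. Also
$\|\Pi(f)\Psi\|^2=\E\la\mathsf p,f\ra^2$, with $\mathsf p=b-\omega\phi$. We have
\[
\phi=v+(X-Y),\qquad \mathsf p=\dot v+(\omega Y-\omega X-X_3),\qquad
Dv=w-3X_2(v-Y).
\]
By \eqref{noise}, the brackets in the first two identities are $O(\sqrt\eps)$ in
$\|\cdot\|_{-2,4}$. For $\ell=\ell_0$, Proposition~\ref{coercive} and
\eqref{X2Z} give
$\|\phi\|_{-2,2}^2+\|\mathsf p\|_{-2,2}^2\le C\la\Psi,G\Psi\ra$. Then (i) for
$\Psi$ follows from Lemma~\ref{besov}(e).

For (ii) we may assume $a\Lambda\le1$, so that convolution with $\theta_\Lambda$
is bounded in all our norms, uniformly in $\Lambda$. Let
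$U=\chi^{1/2}v_\Lambda$. Stationarity gives $\E\la\dot U,\omega U\ra=0$, and
\[
DU=\chi^{1/2}\big(w-3X_2(v-Y)\big)_\Lambda+[\omega,\chi^{1/2}]v_\Lambda .
\]
Hence, by \eqref{X2Z} and Lemma~\ref{besov}(d),(e),
\begin{align*}
\E\big[\|\dot U\|^2+\|U\|^2+\|\partial^aU\|^2\big]&=\E\|DU\|^2\\
&\le|\chi|\Big(C\|w\|_2^2+C\cN(v)+C_\Lambda\eps(1+\cN(v))\Big).
\end{align*}
Commuting $\partial^a$ with $\chi^{1/2}$ costs $C|\chi|\,\|v\|_2^2$, and
$\|v_\Lambda\|_4\le C\|v\|_4$. The two brackets contribute
$C_\Lambda\eps|\chi|$, by Lemma~\ref{besov}(e). Proposition~\ref{coercive} now
gives (ii) for $\Psi$.

By density, both inequalities hold for non-negative $\Psi$ in the form domain.
After enlarging the constants, the difference between the two sides is in each
case a potential plus $-\la\nabla,M\nabla\ra$, with a constant real matrix
$M\ge0$. Its quadratic form does not increase when $\Psi$ is replaced by
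$|\Psi|$. So the inequalities hold for all $\Psi$.
\end{proof}

\subsection{The renormalized force}

Choose $F_\Lambda\in C_c^\infty(\R)$ equal to $t^3$ times a cutoff with values
in $[0,1]$, the cutoff being $1$ on $[-\Lambda,\Lambda]$. Then
$|t^3-F_\Lambda(t)|\le t^4/\Lambda$.

\begin{prop}\label{force}
Let $g\in\cS$, $\Lambda\ge1$ and
$T=\cF(g)-\int g\,F_\Lambda(\phi_\Lambda)$. If $\eps$ is small enough, depending
on $\Lambda$, then for all $R\ge1$
\[
\|G^{-1}TP_R\|\le C_gR^{5/4}\Lambda^{-3/4}.
\]
\end{prop}

\begin{proof}
We take $\ell=\ell_0$.

\smallskip\noindent
\textbf{a)} \emph{Positive wave functions.} Let $\Psi\in\cP$ be normalized and
let $\eta\le\eta_0$. By Lemma~\ref{split} there is an admissible $h$ with
\[
(D+3X_2^\sharp)h=-3X_2^\sharp g,\qquad\|h\|_{\frac34,*}\le C_g\eta .
\]
In particular $|h|\le C_g\eta\chi$ and $\|h\|\le C_g\eta$ almost surely. The
corrected translation $\zeta=g+h$ satisfies $|\zeta|\le C_g\chi$,
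$\cN(\zeta/\chi)\le C_g$, and
\[
(D+3X_2)\zeta=\omega g+3X_2^\flat\zeta .
\]
The rough part $X_2^\sharp$, which could not be paired with $w$, has cancelled.
We compute $\cJ'[\zeta]$ in two ways. By definition,
\[
\cJ'[\zeta]=\E\la b,\omega g\ra+\E\cF(g)+\cJ'[h].
\]
By Lemma~\ref{square},
\[
\cJ'[\zeta]=\E\Big[\la w,\omega g+3X_2^\flat\zeta\ra+\int v^3\zeta+\cR(v;\zeta)\Big].
\]
Since $w-b=X_3+3X_2Z$ and $\E X_3=0$, we obtain
\begin{multline*}
\E\Big[\cF(g)-\int gv^3\Big]
=\E\Big[3\la X_2Z,\omega g\ra+\cR(v;\zeta)\\
+3\la w,X_2^\flat\zeta\ra+\int v^3h\Big]-\cJ'[h].
\end{multline*}
Proposition~\ref{coercive} gives
$1+\|w\|_2^2+\cN(v)\le C\|G^{1/2}\Psi\|^2$. Hence the first two terms on the
right are at most $C_g\sqrt\eps\,\|G^{1/2}\Psi\|^2$, by Lemmas~\ref{rem}
and~\ref{besov}(e). The third is at most
$C_g\sqrt\eps\,\eta^{-1/8}\|G^{1/2}\Psi\|^2$, by Lemma~\ref{split}(i). The last
two are at most $C_g\eta\eps^{-1}\|G^{3/2}\Psi\|^2$, by the bounds on $h$ and
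Lemma~\ref{control}(ii).

It remains to replace $v^3$. The lattice integral of $\theta_\Lambda$ is
$1+O(a\Lambda)$. So for $a\Lambda\le1$, Lemma~\ref{besov}(a),(e) gives
\begin{align*}
\|v-\phi_\Lambda\|_2&\le C(\Lambda^{-3/4}+a\Lambda)\,\cN(v)^{1/2}+C_\Lambda\sqrt\eps,\\
\|\phi_\Lambda\|_4&\le C\|v\|_4+C_\Lambda\sqrt\eps .
\end{align*}
Therefore
$\mathbf E|v^3-F_\Lambda(\phi_\Lambda)|\le C\Lambda^{-3/4}(1+\cN(v))$ once
$\eps$ is small in terms of $\Lambda$. As $|g|\le C_g\chi$, we have proved
\begin{multline}\label{positive}
|\la\Psi,T\Psi\ra|\le C_g\big(\Lambda^{-3/4}+\sqrt\eps\,\eta^{-1/8}\big)\|G^{1/2}\Psi\|^2\\
+C_g\,\eta\eps^{-1}\|G^{3/2}\Psi\|^2
\end{multline}
for all $\eta\le\eta_0$. By homogeneity and density, \eqref{positive} holds for
every non-negative Schwartz function.

\smallskip\noindent
\textbf{b)} \emph{General wave functions.} Let $1\le R\le R'$ and let
$u,u'\ge0$ have norm at most one in $L^2(\cZ)$. The functions
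\[
\Psi_1=R^{-1/2}e^{-G/R}u,\qquad\Psi_2=R'^{-1/2}e^{-G/R'}u'
\]
are non-negative and belong to the Schwartz space. They satisfy
$\|G^{1/2}\Psi_i\|\le1$ and $\|G^{3/2}\Psi_i\|\le R'$. Apply \eqref{positive} to
$\Psi_1$, $\Psi_2$ and $\Psi_1+\Psi_2$, with $\eta=\eta_0(\eps/R')^2$. If
$\eps^{1/4}\le\Lambda^{-3/4}$, polarization gives
\[
|\la\Psi_2,T\Psi_1\ra|\le C_g\Lambda^{-3/4}R'^{1/4}.
\]
Any element of $L^2$ is a combination, with coefficients $\pm1,\pm i$, of four
non-negative functions of no larger norm. Also $\|e^{G/R}P_R\|\le e$. Hence
\[
\|P_{R'}TP_R\|\le C_g\Lambda^{-3/4}R^{1/2}R'^{3/4}.
\]
Finally,
$\|G^{-1}TP_R\|\le\|P_RTP_R\|+\sum_{j\ge1}2(2^jR)^{-1}\|P_{2^jR}TP_R\|$, and the
series converges.
\end{proof}

\section{Propagation of Wigner measures}

\subsection{Weyl operators and the energy}

\begin{lm}\label{weyl}
Let $R\ge1$, $\xi=(f,g)\in\cS^2$, $A=\phi(f)+\Pi(g)$, $P=P_{4R}$ and
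$\tilde A=PAP$. For small $\eps$ and $|\tau|\le1$,
\[
\|P\dot AP\|\le C_{\xi,R},\qquad
\|(e^{i\tau A}-e^{i\tau\tilde A})P_R\|\le C_{\xi,R}\,\eps .
\]
\end{lm}

\begin{proof}
The functions $(1-\Delta^a)g$ are bounded in $\cS$. So \eqref{Heis},
Proposition~\ref{apriori}(i) and Proposition~\ref{force} with $\Lambda=1$ give
$\|G^{-1}\dot AP\|\le C_{\xi,R}$. This proves the first bound and shows that
$\|[G,\tilde A]\|=O(\eps)$.

The finite rank operator $M=(1-P)AP_{2R}$ satisfies
\[
M=G^{-1}MG-i\eps(1-P)G^{-1}\dot AP_{2R}.
\]
The first term has norm at most $\frac12\|M\|$. Thus $\|M\|=O(\eps)$.

Take $\Theta\in C_c^\infty(-\infty,2R)$ equal to $1$ on $[0,R]$. Fourier
inversion gives $\|[\Theta(G),\tilde A]\|=O(\eps)$, and so
\[
A\Theta(G)-\Theta(G)\tilde A=M\Theta(G)+[\tilde A,\Theta(G)]=O(\eps).
\]
By Duhamel's formula, both $e^{i\tau A}\Theta(G)$ and
$e^{i\tau\tilde A}\Theta(G)$ are within $O(\eps)$ of
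$\Theta(G)e^{i\tau\tilde A}$. Multiply on the right by $P_R$.
\end{proof}

\subsection{Existence of Wigner measures}

\begin{prop}\label{wigner}
Assume that $\sup_\eps\Tr[\varrho_\eps H]<\infty$.
\begin{itemize}
\item[\rm(i)] Every sequence $\eps_j\to0$ has a subsequence along which
$\varrho_\eps$ converges to a probability measure $\mu$ on $\cX$, and
$\int\cE\,d\mu\le C\limsup\Tr[\varrho_\eps H]$. Along this subsequence,
$\Tr[\varrho_\eps W(\xi_\eps)]\to\hat\mu(\xi)$ whenever $\xi_\eps\to\xi$ in
$\cS^2$.
\item[\rm(ii)] If two such families converge to $\mu$ and $\mu'$ along the same
sequence, then
$\|\mu-\mu'\|_{TV}\le\liminf\|\varrho_\eps-\varrho'_\eps\|_{\mathcal L^1}$.
\end{itemize}
\end{prop}

\begin{proof}
We adapt the argument of \cite{AN1}. By the Weyl relations and
Proposition~\ref{apriori}(i), the functions $\xi\mapsto\Tr[\varrho_\eps W(\xi)]$
are equicontinuous at each point of the separable space $\cS^2$. A subsequence
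therefore converges pointwise to a continuous function, and the statement on
$\xi_\eps$ holds.

The Husimi measure of $\varrho_\eps$ is a probability measure on
$\cZ\times\cZ$ with characteristic function
$e^{-\eps(\|f\|^2+\|g\|^2)/4}\,\Tr[\varrho_\eps W(f,g)]$. Hence the limit is
positive definite, and Minlos' theorem provides a measure $\mu$ on $(\cS')^2$.
The Husimi map is a contraction from trace norm to total variation. Total
variation is lower semicontinuous under weak convergence of the
finite-dimensional marginals. This proves (ii).

If $f_\eps\to f$ in $\cS$, the laws of $\phi(f_\eps)$ and $\Pi(f_\eps)$ in the
state $\varrho_\eps$ converge weakly to the laws of $\phi(f)$ and $\Pi(f)$ under
$\mu$. Apply this to translates of $\theta_\Lambda$ and of its difference
quotients. Proposition~\ref{apriori}(ii) and Fatou's lemma yield
\[
\int d\mu\int_{\R^2}
\frac{\Pi_\Lambda^2+|\partial\phi_\Lambda|^2+\phi_\Lambda^2+\phi_\Lambda^4}
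{(1+|x|^2/\ell^2)^2}\,dx\le C\limsup\Tr[\varrho_\eps H].
\]
Let $\ell\to\infty$ and then $\Lambda\to\infty$. By Fatou's lemma and weak
lower semicontinuity, $\mu$ is carried by $\cX$ and satisfies the energy bound.
\end{proof}

\subsection{The Liouville equation}

\begin{prop}\label{liouville}
Assume that $\varrho_\eps=P_R\varrho_\eps P_R$ for a fixed $R$. Every sequence
$\eps_j\to0$ has a subsequence along which $\varrho_\eps(t)$ converges to a
measure $\mu_t$ for all $t\in\R$. Moreover $\int\cE\,d\mu_t\le CR$, and for all
$\xi\in\cS^2$
\begin{equation}\label{Liou}
\hat\mu_t(\xi)=\hat\mu_0(\xi)
+i\int_0^t\!\int_{\cX}e^{i\xi(z)}\,\xi(\mathbf v(z))\,d\mu_s(z)\,ds .
\end{equation}
\end{prop}

\begin{proof}
We use the notation of Lemma~\ref{weyl}. Since
$\frac i\eps[H,\tilde A]=P\dot AP$,
\begin{equation}\label{duh}
\frac d{dt}\Tr[\varrho_\eps(t)e^{i\tilde A}]
=i\int_0^1\Tr\big[\varrho_\eps(t)\,e^{i\tau\tilde A}P\dot AP\,e^{i(1-\tau)\tilde A}\big]d\tau .
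\end{equation}
Thus $t\mapsto\Tr[\varrho_\eps(t)W(\xi)]$ is within $O(\eps)$ of a function with
bounded Lipschitz constant. Proposition~\ref{wigner} and a diagonal extraction
over rational times then give the measures $\mu_t$ and the energy bound.

Let $A'=\Pi(f)-\phi(\omega^2g)$ and
\[
\cO_\Lambda=\Lambda\sin(A'/\Lambda)-\int g\,F_\Lambda(\phi_\Lambda).
\]
We have $|A'-\Lambda\sin(A'/\Lambda)|\le A'^2/\Lambda$.
Propositions~\ref{apriori}(i) and~\ref{force} therefore give, for small $\eps$,
\[
\|P(\dot A-\cO_\Lambda)P\|\le C_{\xi,R}\,\Lambda^{-3/4}.
\]
Replace $\dot A$ by $\cO_\Lambda$ in \eqref{duh}. The projections $P$ can be
dropped, because they commute with $\tilde A$ and fix $\varrho_\eps(t)$. As
$\cO_\Lambda$ is bounded uniformly in $\eps$, Lemma~\ref{weyl} then lets us
replace $\tilde A$ by $A$, with an error $O(\eps)$ for fixed $\Lambda$.

By Fourier inversion of $F_\Lambda$, the operator $\cO_\Lambda$ is an absolutely
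convergent superposition of Weyl operators. The Weyl relations,
Proposition~\ref{wigner}(i) and dominated convergence give
\[
\Tr[\varrho_\eps(s)e^{i\tau A}\cO_\Lambda e^{i(1-\tau)A}]
\longrightarrow\int e^{i\xi(z)}\,\cO^{\rm cl}_\Lambda(z)\,d\mu_s(z).
\]
Here $\cO^{\rm cl}_\Lambda$ is given by the same formula as $\cO_\Lambda$, on
$\R^2$ and with $1-\Delta$ in place of $\omega^2$. So \eqref{Liou} holds with
$\cO_\Lambda^{\rm cl}$ in place of $\xi\circ\mathbf v$, up to an error
$C_{\xi,R}|t|\Lambda^{-3/4}$. As $\Lambda\to\infty$, $\cO^{\rm cl}_\Lambda$
converges pointwise on $\cX$ to $\xi\circ\mathbf v$, and
$|\cO^{\rm cl}_\Lambda|\le C_\xi(1+\cE)$. This proves \eqref{Liou}.
\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{unique}
The measures of Proposition~\ref{liouville} satisfy $\mu_t=(\Phi_t)_*\mu_0$.
\end{prop}

\begin{proof}
We treat $t\in[0,T]$; negative times are similar. Take a dense sequence
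$(\xi_j)$ in $\cS^2$. The map $z\mapsto(\xi_j(z))_j$ is a continuous injection
of $\cX$ into $\R^{\N}$, so its image and its inverse are Borel. Put
$c_j=\xi_j\circ\mathbf v$ on this image and $c_j=0$ elsewhere. By \eqref{Liou}
and Fourier inversion, the images of the measures $\mu_t$ satisfy the hypotheses
of Theorem~\ref{superposition}.

We obtain a measure on curves whose marginals are these images. By the energy
bound and Fubini's theorem, almost every curve starts in $\cX$, lies in $\cX$
for almost every time, and satisfies $\int_0^T\cE(z(t))dt<\infty$. Since
$\|\mathbf v(z)\|_{L^2\times H^{-1}}\le C(1+\cE(z))$, the function
$z(0)+\int_0^t\mathbf v(z(s))ds$ is continuous with values in
$L^2\times H^{-1}$. It has the same coordinates $\xi_j$ as the curve. By
Proposition~\ref{flow} it equals $\Phi_tz(0)$.
\end{proof}

\subsection{General data}

\begin{proof}[Proof of Theorem~\ref{main}]
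For large integers $R$ let
$\varrho_\eps^R=P_R\varrho_\eps P_R/\Tr[\varrho_\eps P_R]$. Assumption (A2)
gives $\Tr[\varrho_\eps(1-P_R)]\le CR^{-\delta}$, and hence
\begin{equation}\label{trunc}
\sup_{\eps,\,t}\|\varrho_\eps(t)-\varrho_\eps^R(t)\|_{\mathcal L^1}\le CR^{-\delta/2}.
\end{equation}
Given a sequence $\eps_j\to0$, Propositions~\ref{liouville} and~\ref{unique}
provide a subsequence along which $\varrho^R_\eps(t)$ converges to
$(\Phi_t)_*\mu^R$, for all $R$ and $t$. By Proposition~\ref{wigner}(ii) and
\eqref{trunc}, $\mu^R$ converges in total variation to a probability measure
$\mu$ on $\cX$. Push-forward is a contraction in total variation. So
\eqref{trunc} shows that $\varrho_\eps(t)$ converges to $(\Phi_t)_*\mu$ along
the subsequence, for all $t$. The case $t=0$ is the first assertion. The second
follows by applying this to arbitrary subsequences of the given sequence.
\end{proof}

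\section{Examples}

We obtain examples by acting on the interacting vacuum. Call a probability
measure $\mu$ with $\int\cE\,d\mu<\infty$ \emph{attained} if the conclusion of
Theorem~\ref{reach} holds for it.

\begin{proof}[Proof of Theorem~\ref{reach}]
The set of attained measures is convex and has the following properties.
\begin{itemize}
\item \emph{It contains $\delta_0$.} Apply Proposition~\ref{wigner}(i) to the
ground state, whose energy is zero.
\item \emph{It is invariant under $\Phi_t$.} This follows from
Theorem~\ref{main} and the conservation of both energies.
\item \emph{It is invariant under the kicks $(\phi,\Pi)\mapsto(\phi,\Pi+f)$,
$f\in\cS$.} Indeed, $U_f=e^{i\phi(f)/\eps}$ satisfies
\[
U_f^*\Pi(g)U_f=\Pi(g)+\la f,g\ra,\qquad
U_f^*HU_f=H+\Pi(f)+\tfrac12\|f\|^2 .
\]
By Proposition~\ref{apriori}(i), $\Pi(f)$ has bounded second moment. So its
expectation converges to the classical one, and so does the new energy.
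\item \emph{It is closed.} Suppose that the $\mu_n$ are attained,
$\hat\mu_n\to\hat\mu$ pointwise, and $\int\cE\,d\mu_n\to\int\cE\,d\mu<\infty$.
Let $n$ tend to infinity slowly with $1/\eps$. The energies converge, and the
characteristic functions converge on a countable dense set. By
Proposition~\ref{wigner}(i), $\mu$ is attained.
\end{itemize}
Hence the set of $z$ such that $\delta_z$ is attained is closed in $\cX$,
contains $0$, and is invariant under the flow and under all kicks in $L^2$. Let
$f\in\cS$, and let $u$ solve \eqref{KG} with data $(0,f/\tau)$. With
$\omega_0=(1-\Delta)^{1/2}$,
\[
u(t)=\frac{\sin t\omega_0}{\tau\omega_0}f
-\int_0^t\frac{\sin(t-s)\omega_0}{\omega_0}\,u(s)^3\,ds .
\]
For $0\le t\le\tau$ the first term is bounded in $H^1$ by $\|f\|_{H^1}$, and the
second by $C\tau\sup_{s\le t}\|u(s)\|_{H^1}^3$. A continuity argument gives
$u(\tau)\to f$ in $H^1$ as $\tau\to0$. After a second kick we reach
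$(u(\tau),\Pi)$ for any $\Pi\in L^2$. So every Dirac mass is attained. By the
law of large numbers, any $\mu$ of finite mean energy is a limit of finite
convex combinations of Dirac masses, with convergence of the energy.
\end{proof}

The same construction gives a statement about vacuum expectation values alone.
It says that the full nonlinear response of the $\Phi^4_3$ vacuum to a source is
classical to leading order.

\begin{cor}
Let $t_1\le\dots\le t_n\le t$ and $f_1,\dots,f_n,g\in\cS$. Put
$\phi(t,f)=e^{itH/\eps}\phi(f)e^{-itH/\eps}$ and
$U=e^{i\phi(t_n,f_n)/\eps}\cdots e^{i\phi(t_1,f_1)/\eps}$. Let $u$ be the finite
energy solution of
\[
\partial_t^2u-\Delta u+u+u^3=\sum_j\delta(t-t_j)f_j
\]
which vanishes before $t_1$. Then
\[
\lim_{\eps\to0}\ \limsup_{(a,L)\to(0,\infty)}
\Big|\la U\Omega,e^{i\phi(t,g)}U\Omega\ra-e^{i\int_{\R^2}u(t)g}\Big|=0 .
\]
\end{cor}

\begin{proof}
The vector $e^{-itH/\eps}U\Omega$ is obtained from $\Omega$ by finitely many
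kicks and evolutions. By the previous proof, the difference tends to zero for
every choice of cutoffs satisfying (A1). Choose cutoffs which realize the upper
limit up to $\eps$.
\end{proof}

\appendix

\section{Weighted Besov norms on the lattice}

The estimates below are of a standard type; compare \cite{MP,GH}. We write $|y|$
for the distance to $0$ in $\T$, $\la y\ra=(1+|y|^2)^{1/2}$, and
$\delta_yu=u(\cdot+y)-u$.

\begin{lm}\label{besov}
Let $p,p_1,p_2\in[1,\infty]$ with $1/p=1/p_1+1/p_2$. The following hold with
constants independent of $a$, $L$, $\ell$ and of these exponents.
\begin{itemize}
\item[\rm(a)] For $0<s<1$, $\|u\|_{s,p}$ is equivalent to
$\|u\|_p+\sup_{0<|y|\le1}|y|^{-s}\|\delta_yu\|_p$, also for $p=*$. Hence the
Leibniz rule holds: a product is estimated by putting the regularity $s$ on one
factor at a time and using H\"older's inequality. Also
$\|u/\chi\|_{s,\infty}\le C\|u\|_{s,*}$.
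\item[\rm(b)] For $0<s<s'<1$, we have $|\mathbf E[u]|\le C\|u\|_{-s,1}$ and
\[
\|uv\|_{-s,p}\le C\|u\|_{-s,p_1}\|v\|_{s',p_2},\qquad
\|uv\|_{-s,*}\le C\|u\|_{-s,\infty}\|v\|_{s',*}.
\]
\item[\rm(c)] $\|\omega u\|_{s-1,p}\le C\|u\|_{s,p}$. For stationary $U$,
$\|D^{-1}U\|_{s+1,p}\le C\|U\|_{s,p}$. Both hold also for $p=*$.
\item[\rm(d)] For $\alpha\in\{\frac12,1\}$,
\begin{align*}
\|\chi^{-1}\Gamma(u,\chi\psi)\|_{\frac1{10},p}&\le C\|u\|_{\frac12,p_1}\|\psi\|_{\frac23,p_2},\\
\|\chi^{-\alpha}[\omega,\chi^\alpha]u\|_2&\le C\ell^{-1}\|u\|_{\frac34,2}.
\end{align*}
\item[\rm(e)] For $f\in\cS$, $\|f\|_{4,*}$ is bounded by a fixed Schwartz
seminorm. For deterministic $f\in\cZ$,
$(\E\la u,f\ra^2)^{1/2}\le C|\chi|\,\|u\|_{-2,2}\|f\|_{3,*}$. If
$a\Lambda\le1$, then
$\|u_\Lambda\|_p+\|\partial^au_\Lambda\|_p\le C_\Lambda\|u\|_{-2,p}$.
\end{itemize}
\end{lm}

\begin{proof}
The symbol $\omega$ is smooth and periodic, with $1\le\omega\le3/a$ and
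$|\partial^\gamma\omega|\le C_\gamma\omega^{1-|\gamma|}$. Moreover
\begin{equation}\label{symbol}
\omega(k+l)\le\omega(k)+\omega(l),\qquad
\int_{\omega\le M}dk\le CM^2\quad(M\ge1).
\end{equation}
The weight satisfies $\chi(x+y)\le C\la y\ra^4\chi(x)$. Its derivatives of order
one and two are bounded by $C\ell^{-1}\chi$, and the same is true for
$\chi^{1/2}$. In particular $\|u(\cdot+y)\|_p\le C\la y\ra^4\|u\|_p$, also for
$p=*$.

Let $\vartheta'\in C_c^\infty(\frac14,4)$ and let $\kappa$ be the convolution
kernel of $\vartheta'(\omega/K)$. Integration by parts on the dual group of
$a\mathbb Z^2$, followed by periodization, gives
\begin{equation}\label{kernel}
\int|\kappa(y)|\,\la Ky\ra^Ndy\le C_N,
\end{equation}
where $C_N$ involves finitely many derivatives of $\vartheta'$. Also
$\int\kappa=0$ for $K\ge4$. Applying the same argument to $\omega^s\tilde S_K$,
$e^{-t\omega}\tilde S_K$ and $\delta_y\tilde S_K$, we find that these operators
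have norms at most
\[
C_sK^s,\qquad Ce^{-Kt/8},\qquad C\min(1,K|y|)\la y\ra^4
\]
for each $\|\cdot\|_p$. The first two bounds prove (c). Summing the third over
$K$ gives one inequality in (a). The other follows from
$S_Ku=\int\kappa(-y)\,\delta_yu\,dy$ for $K\ge4$.

(b) By \eqref{symbol}, $S_K(S_Iu\,S_Jv)$ vanishes unless the two largest of
$I,J,K$ differ by a factor at most $8$. The sum of $I^sJ^{-s'}$ over the
remaining pairs $(I,J)$ is at most $CK^s$. This proves the product estimates.
The bound on $\mathbf E[u]$ follows from
$\int\chi u=\sum_K\int S_Ku\,\tilde S_K\chi$ and
$|\tilde S_K\chi|\le CK^{-1}\chi$.

(d) Write $\omega u=u-\int J(y)\,\delta_yu\,dy$, with an even kernel $J$.
Applying \eqref{kernel} to each $\omega S_K$ gives
$\int|J(y)|\,|y|^s\la y\ra^Ndy\le C_{s,N}$ for $s>1$. A direct computation gives
\begin{align*}
\Gamma(u,\zeta)&=u\zeta+\int J(y)\,\delta_yu\,\delta_y\zeta\,dy,\\
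[\omega,\chi]u&=u\,(\omega-1)\chi-\int J(y)\,\delta_yu\,\delta_y\chi\,dy .
\end{align*}
For $0<s_0<s<1$ we have
$\|\delta_yu\|_{s_0,p}\le C|y|^{s-s_0}\la y\ra^4\|u\|_{s,p}$ and
$\|\delta_yu\|_p\le C|y|^s\la y\ra^4\|u\|_{s,p}$. Moreover
\[
\chi^{-1}\delta_y(\chi\psi)=\delta_y\psi+(\delta_y\chi/\chi)\,\psi(\cdot+y),
\]
and $\delta_y\chi/\chi$ is bounded and Lipschitz, with norm at most
$C\ell^{-1}|y|\la y\ra^4$. By (a),
\[
\|\delta_yu\cdot\chi^{-1}\delta_y(\chi\psi)\|_{\frac1{10},p}
\le C|y|^{\frac12+\frac23-\frac1{10}}\la y\ra^N\|u\|_{\frac12,p_1}\|\psi\|_{\frac23,p_2}.
\]
The exponent of $|y|$ exceeds $1$, which gives the first estimate. For the
second, evenness of $J$ expresses $(\omega-1)\chi$ through second differences,
so that $|(\omega-1)\chi|\le C\ell^{-1}\chi$. The integral term is bounded as
before, with the power $|y|^{7/4}$. The case of $\chi^{1/2}$ is identical.

(e) We have $\|f\|_{4,*}\le C\|(1-\Delta^a)^2f\|_*$ and
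$\chi^{-1}\le C\la x\ra^4$, which gives the first statement. For the second,
write $\la u,f\ra=\sum_K\la S_Ku,\tilde S_Kf\ra$. For the third, write
$u_\Lambda=(\omega^4\theta_\Lambda)*\omega^{-4}u$ and use
$\|\omega^{-4}u\|_p\le C\|u\|_{-2,p}$; the same applies to
$\partial^au_\Lambda$.
\end{proof}

\section{Gaussian estimates}

\begin{lm}\label{gauss}
For $p<\infty$ and $\eps\le1$, each of the following norms is at most
$C_p\sqrt\eps$:
\begin{gather*}
\|X\|_{-\frac12,p},\qquad\|X_2\|_{0,p},\qquad\|X_3\|_{-\frac12,p},\qquad\|Y\|_{\frac12,p},\\
\|X_4\|_{-\frac1{20},p},\qquad\|X_5\|_{-\frac35,p},\qquad
\|XY\|_{-\frac35,p},\qquad\|XY^2\|_{-\frac35,p}.
\end{gather*}
\end{lm}

\begin{proof}
Each field $F$ in the list is a polynomial in a Gaussian process, and is
translation invariant in law. Define $\sigma_F$ by
$\E F(x)F(0)=\int\sigma_F(k)e^{ikx}dk$. By hypercontractivity,
\[
\|S_KF\|_p^2\le C_p\int_{K/2\le\omega\le2K}\sigma_F\,dk .
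\]
Each field is homogeneous of degree at least $\frac12$ in $\eps$, so we set
$\eps=1$. We use two observations.

First, suppose that $|\kappa|\le CM^{-\nu}$, where $M=\max_i\omega_i$, and that
$n-2-2\nu<0$. If $k_1+\dots+k_n=k$, then $M\ge\omega(k)/n$. Integrate over all
momenta except the largest, on each dyadic range of $M$, and use \eqref{symbol}.
This gives
\begin{equation}\label{chaos}
\sigma_{I_n[\kappa]}\le C\omega^{n-2-2\nu},\qquad
\|I_n[\kappa]\|_{\nu-\frac n2,p}\le C_p .
\end{equation}
Second, let $F$ and $F'$ lie in homogeneous chaoses, and let $F\diamond F'$ be
the top order component of their product. Its kernel is the symmetrization of
the tensor product of the two kernels. Therefore
\begin{equation}\label{diamond}
\sigma_{F\diamond F'}\le C\,\sigma_F*\sigma_{F'} .
\end{equation}

The bounds on $X$, $X_2$ and $X_3$ follow from \eqref{chaos}, with $\nu=0,1,1$.
The bound on $Y$ then follows from Lemma~\ref{besov}(c).

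\smallskip\noindent
\emph{The fields $X_4$ and $X_5$.} We expand the products by Wick's formula.
Splitting the integral at $\omega(l)=\omega(k)/2$ and $\omega(l)=2\omega(k)$
gives
\[
\int\omega(k-l)^{-\alpha}\omega(l)^{-2}dl\le C\omega(k)^{-\alpha}\log(1+\omega(k)),
\qquad\alpha=1,2 .
\]
With \eqref{diamond}, this handles $X_2\diamond X_2$ and $X_2\diamond X_3$. The
terms with one contraction are of the form $I_2[\kappa]$ and $I_3[\kappa]$, with
\begin{equation}\label{one}
|\kappa|\le C\int\frac{dl}{\omega(l)^2(\omega(l)+M)}
\le C\,\frac{\log(1+M)}M\le CM^{-19/20}.
\end{equation}
So \eqref{chaos} applies to them. The double contraction in $X_2^2$ is $\beta$.
Let
\[
\Sigma=\omega_1+\omega_2+\omega_{12},\qquad
\Sigma_k=\omega_1+\omega_2+\omega(k)+\omega(k_1+k_2+k).
\]
The double contraction in $X_2X_3$, minus $3\beta X$, is $I_1[\kappa]$ with
\[
\kappa(k)=\frac32\iint\frac1{\omega_1\omega_2\Sigma}
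\Big(\frac1{\Sigma_k}-\frac1\Sigma\Big)dk_1dk_2 .
\]
By \eqref{symbol}, $0\le\Sigma_k-\Sigma\le2\omega(k)$. The region where $\Sigma$
is comparable to $M$ thus contributes at most $C\min(1,\omega(k)/M)$. Hence
$|\kappa(k)|\le C\log(1+\omega(k))$, and \eqref{chaos} applies with
$\nu=-\frac1{10}$.

\smallskip\noindent
\emph{The fields $XY$ and $XY^2$.} Let $Q(x)$ be the contraction of $X(x)$ with
$Y(x)$. Contraction with a fixed Gaussian variable is a derivation. So, with
$\diamond$ extended linearly,
\[
XY=X\diamond Y+Q,\qquad XY^2=X\diamond Y^2+2YQ .
\]
By \eqref{symbol}, $\int_{\omega(k)\le2K}\omega(k-l)^{-1}dk\le CK$ uniformly in
$l$. Applying \eqref{diamond} to each chaos component of $F\in\{Y,Y^2\}$, we get
\[
\|X\diamond F\|_{-\frac12,p}^2\le C_p\,\E F(0)^2\le C_p .
\]
Next, $Q(t)=\int_0^\infty I_2[\kappa_s](t-s)\,ds$, where
\[
0\le\kappa_s(k_1,k_2)\le C\int\frac{e^{-s\omega(l)}}{\omega(l)(\omega(l)+M)}\,dl .
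\]
The covariance of $\wick{\hat X(k_1)\hat X(k_2)}$ at two different times is its
covariance at equal times, multiplied by a number in $[0,1]$. Hence
$\sigma_Q\le\sigma_{I_2[\kappa]}$ with $\kappa=\int_0^\infty\kappa_s\,ds$, and
this kernel obeys \eqref{one}. Thus $\|Q\|_{-1/20,p}\le C_p$. Finally,
Lemma~\ref{besov}(b) bounds $YQ$.
\end{proof}

\section{The superposition principle}

We use the following result \cite[Theorem 7.1]{AT}.

\begin{thm}\label{superposition}
Let $(\nu_t)_{0\le t\le T}$ be a weakly continuous family of Borel probability
measures on $\R^{\N}$. Let $c_j$, $j\in\N$, be Borel functions with
$\int_0^T\!\int|c_j|\,d\nu_t\,dt<\infty$. Assume that
\[
\frac d{dt}\int F\,d\nu_t=\int\sum_jc_j\,\partial_jF\,d\nu_t
\]
in the sense of distributions, for every smooth function $F$ of finitely many
coordinates which is bounded together with its first derivatives. Then there is
a probability measure on $C([0,T];\R^{\N})$ with time marginals $\nu_t$, which
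is concentrated on curves $\gamma$ satisfying
$\gamma_j(t)=\gamma_j(0)+\int_0^tc_j(\gamma(s))\,ds$ for all $j$ and $t$.
\end{thm}

\begin{thebibliography}{99}
\small
\bibitem{AT} L.~Ambrosio, D.~Trevisan, Well-posedness of Lagrangian flows and
continuity equations in metric measure spaces, \emph{Anal. PDE} 7 (2014).
\bibitem{AF} Z.~Ammari, M.~Falconi, Bohr's correspondence principle for the
renormalized Nelson model, \emph{SIAM J. Math. Anal.} 49 (2017).
\bibitem{AL} Z.~Ammari, Q.~Liard, On uniqueness of measure-valued solutions to
Liouville's equation of Hamiltonian PDEs, \emph{Discrete Contin. Dyn. Syst.} 38
(2018).
\bibitem{AMZ} Z.~Ammari, J.~Malartre, M.~Zerzeri, Higher-order approximation of
coherent state dynamics in self-interacting quantum field theories,
arXiv:2603.06026.
\bibitem{AN1} Z.~Ammari, F.~Nier, Mean field limit for bosons and infinite
dimensional phase-space analysis, \emph{Ann. Henri Poincar\'e} 9 (2008).
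\bibitem{AN2} Z.~Ammari, F.~Nier, Mean field propagation of
infinite-dimensional Wigner measures with a singular two-body interaction
potential, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 14 (2015).
\bibitem{AZ} Z.~Ammari, M.~Zerzeri, On the classical limit of self-interacting
quantum field Hamiltonians with cutoffs, \emph{Hokkaido Math. J.} 43 (2014).
\bibitem{BG1} N.~Barashkov, M.~Gubinelli, A variational method for $\Phi^4_3$,
\emph{Duke Math. J.} 169 (2020).
\bibitem{BG2} N.~Barashkov, M.~Gubinelli, On the variational method for
Euclidean quantum fields in infinite volume, \emph{Probab. Math. Phys.} 4
(2023).
\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich, A.~Sokal, A new proof of the existence
and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field
theories, \emph{Comm. Math. Phys.} 91 (1983).
\bibitem{Don} M.~Donald, The classical field limit of $P(\varphi)_2$ quantum
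field theory, \emph{Comm. Math. Phys.} 79 (1981).
\bibitem{FO} J.~Feldman, K.~Osterwalder, The Wightman axioms and the mass gap
for weakly coupled $(\varphi^4)_3$ quantum field theories, \emph{Ann. Physics}
97 (1976).
\bibitem{Gl} J.~Glimm, Boson fields with the $\wick{\Phi^4}$ interaction in
three dimensions, \emph{Comm. Math. Phys.} 10 (1968).
\bibitem{GJ} J.~Glimm, A.~Jaffe, Positivity of the $\varphi^4_3$ Hamiltonian,
\emph{Fortschr. Phys.} 21 (1973).
\bibitem{GH} M.~Gubinelli, M.~Hofmanov\'a, A PDE construction of the Euclidean
$\Phi^4_3$ quantum field theory, \emph{Comm. Math. Phys.} 384 (2021).
\bibitem{HW} M.~Hairer, H.~Weber, Large deviations for white-noise driven,
nonlinear stochastic PDEs in two and three dimensions, \emph{Ann. Fac. Sci.
Toulouse Math.} 24 (2015).
\bibitem{Hep} K.~Hepp, The classical limit for quantum mechanical correlation
functions, \emph{Comm. Math. Phys.} 35 (1974).
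\bibitem{Hol} C.~J.~Holland, A new energy characterization of the smallest
eigenvalue of the Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 30
(1977).
\bibitem{KM} T.~Klose, A.~Mayorcas, Large deviations of the $\Phi^4_3$ measure
via stochastic quantisation, preprint (2024).
\bibitem{LP} Q.~Liard, B.~Pawilowski, Mean field limit for bosons with compact
kernels interactions by Wigner measures transportation, \emph{J. Math. Phys.} 55
(2014).
\bibitem{MS} J.~Magnen, R.~S\'en\'eor, The infinite volume limit of the
$\varphi^4_3$ model, \emph{Ann. Inst. H. Poincar\'e A} 24 (1976).
\bibitem{Mal} J.~Malartre, An Egorov-type theorem for analytic Wick observables
in quantum field theory, arXiv:2610.39806.
\bibitem{MP} J.~Martin, N.~Perkowski, Paracontrolled distributions on Bravais
lattices and weak universality of the 2d parabolic Anderson model, \emph{Ann.
Inst. H. Poincar\'e Probab. Statist.} 55 (2019).
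\end{thebibliography}

\end{document}
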